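\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\intensity}{int}
\DeclareMathOperator{\SL}{SL}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Gr}{\mathcal{G}}
\newcommand{\Rel}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\acts}{\curvearrowright}

\title{A converse to Mellick's criterion and the failure of fixed price in rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

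\begin{document}
\maketitle

\begin{abstract}
Mellick showed that a unimodular locally compact group has fixed price one if it contains a doubly recurrent amenable subgroup. We prove that for connected groups this condition is also necessary. The main step is that no non-elementary hyperbolic unimodular locally compact group has fixed price one. As an application, the rank one simple Lie groups not locally isomorphic to $\SL(2,\RR)$, all of their lattices, and all infinite hyperbolic Kazhdan groups fail to have fixed price. We also show that amenability in Mellick's criterion cannot be weakened to fixed price one. The proof folds a cheap graphing in the manner of Stallings, and uses the near hyperfiniteness of sparse factors of IID to show that the folding can never fill the group.
\end{abstract}

\section{Introduction}

The \emph{cost} of a probability measure preserving (pmp) action, defined by Levitt \cite{Lev} and developed by Gaboriau \cite{Gab}, is the least average number of edges per point needed to connect its orbits. A group has \emph{fixed price} if all of its essentially free pmp actions have the same cost. These notions extend to locally compact second countable unimodular (lcscu) groups \cite{AM}, and fixed price one passes from such a group to all of its lattices.

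By a criterion of Gaboriau, a countable group has fixed price one as soon as some weakly normal subgroup does. Mellick found a locally compact version, based on the following notion.

\begin{defn}
A closed, noncompact, unimodular subgroup $A<G$ is \emph{doubly recurrent} if the diagonal action $G\acts (G/A)^2$ is conservative.
\end{defn}

Theorem 1.1 of \cite{Mel} says that an lcscu group with an amenable doubly recurrent subgroup has fixed price one. We show that among connected groups there are no other examples.

\begin{thm}\label{main}
For a connected noncompact lcscu group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ has fixed price one,
\item $G$ has an amenable doubly recurrent subgroup,
\item there is no compact normal subgroup $N<G$ such that $G/N$ is a simple Lie group of real rank one.
\end{enumerate}
\end{thm}

The new content is a lower bound on cost, which holds in greater generality. A locally compact group is \emph{non-elementary hyperbolic} if it is compactly generated, its word metric is Gromov hyperbolic, and its boundary has more than two points.

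\begin{thm}\label{hyp}
Every non-elementary hyperbolic lcscu group $G$ has an essentially free pmp action of cost strictly greater than one. If $G$ is discrete, the Bernoulli shift $G\acts[0,1]^G$ is such an action.
\end{thm}

For nondiscrete $G$ it follows that the Poisson point process has cost greater than one, since its cost is maximal \cite{AM}. We also obtain the final form of the theorem on products in \cite{Mel}.

\begin{thm}\label{products}
Let $G_1$ be a connected noncompact semisimple real Lie group with finite centre, and $G_2$ any lcscu group. Then $G_1\times G_2$ has fixed price one if and only if $G_1$ has real rank at least two or $G_2$ is noncompact.
\end{thm}

The group $\SL(2,\RR)$ has fixed price greater than one \cite{CGMTD}. In rank one it is the only example, up to local isomorphism.

\begin{thm}\label{rankone}
Let $G$ be a connected simple Lie group of real rank one with finite centre, not locally isomorphic to $\SL(2,\RR)$. Then neither $G$ nor any lattice in $G$ has fixed price. Likewise, no infinite hyperbolic group with property (T) has fixed price.
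\end{thm}

This covers the fundamental group of every finite volume hyperbolic $3$-manifold. Hutchcroft and Pete \cite{HP} proved that infinite Kazhdan groups have cost one and left open whether they have fixed price one. Theorem \ref{rankone} gives a negative answer.

Finally, the discrete criterion suggests replacing amenability in Mellick's theorem by fixed price one. This is not possible.

\begin{thm}\label{sharp}
There is an lcscu group without fixed price one which has a doubly recurrent subgroup of fixed price one. The subgroup can be taken to be a lattice. Moreover, fixed price one is not a measure equivalence invariant of countable groups.
\end{thm}

The closest earlier results are the following.
\begin{enumerate}
\item Higher rank semisimple real Lie groups have fixed price one, by Fr\k{a}czyk, Mellick and Wilkens \cite{FMW}.
\item So do products of two infinite countable groups, by Khezeli \cite{Khe}. Bevilacqua and Bowen \cite{BB} extended Mellick's criterion, for countable groups, to infinite measure preserving actions.
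\item Slutsky \cite{Slu} gave a criterion which covers higher rank groups over local fields and all products of two noncompact compactly generated lcscu groups.
\item A preprint of OpenAI \cite{OAI} gives the first group without fixed price, an amalgam $F*_J(J\times\ZZ)$ with $F$ free of rank $100$.
\end{enumerate}
The positive halves of Theorems \ref{main} and \ref{products} are short deductions from \cite{Mel,FMW,Slu}. The lower bound in \cite{OAI} passes to random permutation actions of $F$, and bounds the ranks of associated finitely presented groups by saturating a small set of letters and shortening a labelled graph. Our argument also combines saturation with shortening, but it uses no finite models and no result of \cite{OAI}. To our knowledge, no hyperbolic group with vanishing first $\ell^2$-Betti number was known to have a free action of cost greater than one.

The strategy has two steps:
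\begin{enumerate}
\item Show that sparse subsets of a Bernoulli action can be cut into finite pieces at small relative expense.
\item Show that a hyperbolic graph with this property has cost greater than one.
\end{enumerate}
The first phenomenon is due to Fr\k{a}czyk \cite{Fra}, who proved that sparse factor of IID subsets of exact groups are approximately hyperfinite. We need a version with multiplicities and with compact stabilisers, and we prove it directly. The second step adapts Stallings folds \cite{Sta}, in the coarse form used for instance by Kapovich and Weidmann \cite{KW}, to measured graphs. It rests on a coarse analogue of the theorem of Benjamini and Eldan \cite{BE} that the convex hull of $n$ points in hyperbolic space has volume $O(n)$.

We do not compute the costs in Theorem \ref{hyp}, and we do not claim that (1) implies (2) in Theorem \ref{main} for disconnected groups.

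\textbf{Outline of paper}: Section \ref{background} collects the background on cost and hyperbolic geometry. Sections \ref{smallsets} and \ref{lower} carry out the two steps. Section \ref{applications} deduces the theorems above.

\section{Background}\label{background}

\subsection{Cost}

A \emph{pmp graph} is a Borel graph $\Gr$ of bounded degree on a standard probability space $(Y,\mu)$ whose connectedness relation $\Rel$ preserves $\mu$. We write $d$ for the graph metric, $W^{+r}$ for the $r$-neighbourhood of a set $W$, and $\beta_r$ for a uniform bound on the size of $r$-balls. Null sets are discarded without comment.

Let $V$ be a standard Borel space with a countable-to-one Borel \emph{position} map to $Y$. Its \emph{intensity} $\intensity(V)$ is the expected number of elements positioned at a $\mu$-random point. By mass transport, moving positions within $\Rel$-classes does not change the intensity. In particular, sets of edges have a well-defined intensity. The cost of $\Rel$ is the infimal edge intensity of a Borel graph with the same components as $\Gr$. We use these standard facts \cite{Gab,KM}.
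\begin{itemize}
\item[(C1)] For relations preserving a finite measure, cost minus total measure is unchanged by restriction to a complete section.
\item[(C2)] In a measure preserving multigraph with finite vertex intensity, the edge intensity is at least the vertex intensity minus the intensity of the finite components.
\item[(C3)] Cost does not increase when passing to an extension of a free action. An increasing union of aperiodic relations of cost one has cost one.
\end{itemize}
For a free pmp action of an lcscu group, $\cost-1$ is the corresponding quantity for the orbit relation on a cross-section, multiplied by the intensity of the cross-section \cite{AM}. Inducing an action from a closed unimodular subgroup of finite covolume leaves the cross-section relation unchanged, so it divides $\cost-1$ by the covolume.

\subsection{Families of sets}

Suppose $V$ as above carries a Borel equivalence relation, each class of which lies over a single component of $\Gr$. A \emph{family} $W$ assigns to each class $A$, in a Borel way, a subset $W_A$ of that component. Its \emph{multiplicity} and \emph{volume} are
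\[
M(y)=\#\{A\mid y\in W_A\},\qquad \vol(W)=\int M\,d\mu .
\]
By mass transport, $\vol(W^{+r})\le\beta_r\vol(W)$.

By an \emph{invariant random partition into finite cells} we mean a finite Borel subrelation of a class-bijective pmp extension of $\Rel$.

\begin{defn}\label{smalldef}
A pmp graph is \emph{hyperfinite on small sets} if for each $\eta>0$ there is $\theta>0$ with the following property. For every measurable $M\colon Y\to\NN_0$ with $\int M\le\theta$, some invariant random partition into finite cells satisfies
\[
\int\sum_{y'\sim y}\min\{M(y),M(y')\}\,\PP[\,y,y'\text{ lie in different cells}\,]\,d\mu(y)\le\eta\int M\,d\mu .
\]
\end{defn}

\subsection{Hyperbolic graphs}

Write $(x|y)_p=\frac12(d(p,x)+d(p,y)-d(x,y))$. Consider a connected graph and an integer $\delta\ge1$ such that geodesic triangles are $\delta$-slim and
\begin{equation}\label{four}
(x|z)_p\ge\min\{(x|y)_p,(y|z)_p\}-\delta .
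\end{equation}
The symbol $O(\delta)$ stands for a quantity bounded by an absolute constant times $\delta$. We fix a sufficiently large integer multiple $K$ of $\delta$, and put $L=20K$. In any metric space,
\begin{equation}\label{metric}
(x|y)_p+(p|y)_x=d(p,x)\qquad\text{and}\qquad (u|z)_p\le(y|z)_p+(p|y)_u .
\end{equation}

A point $p$ is an \emph{$R$-median} of $y_1,y_2,y_3$ if $(y_i|y_j)_p\le R$ for $i\ne j$. The $y_i$ need not be distinct. The \emph{hull} of a set $A$ is the union of all geodesics between points of $A$. It is connected, and hulls commute with increasing unions. A \emph{bridge} between two hulls is a geodesic realising the distance between them. The following facts are standard consequences of \eqref{four} and slimness, see \cite[III.H]{BH}.

\begin{itemize}
\item[(G1)] Let $p$ be an $R$-median of $y_1,y_2,y_3$. For any $x$, at least two indices satisfy $(x|y_i)_p\le R+\delta$. If $(y_i|y_i')_p>R+2\delta$ for all $i$, then $p$ is an $(R+2\delta)$-median of the $y_i'$. Two $R$-medians of one triple are $O(R+\delta)$ apart.
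\item[(G2)] We have $d(p,[x,y])=(x|y)_p+O(\delta)$. If $p\in[x,y]$ and $|(y|z)_x-d(x,p)|\le r$, then $p$ is an $(r+\delta)$-median of $x,y,z$.
\item[(G3)] Suppose $(x_{i-1}|x_{i+1})_{x_i}\le\kappa$ for $0<i<r$, and $d(x_i,x_{i+1})>2\kappa+3\delta$ for $0<i<r-1$. Then $(x_0|x_r)_{x_i}\le\kappa+2\delta$ for all $i$.
\item[(G4)] A geodesic between two points of a hull $Q$ lies in $Q^{+2\delta}$. If $a\in Q$ is nearest to $y$, then $(y|q)_a=O(\delta)$ for all $q\in Q$.
\item[(G5)] Suppose hulls $Q,Q'$ are at distance at least $K$. Then $(q|q')_m=O(\delta)$ for all $q\in Q$, $q'\in Q'$ and all $m$ on a bridge. Corresponding endpoints of two bridges are $O(\delta)$ apart.
\end{itemize}
Here (G3) follows by induction from \eqref{four}, and (G5) follows by applying (G3) to $q,a,b,q'$, where $[a,b]$ is the bridge.

\begin{lem}\label{count}
For each $R$ there is $c_R$, depending only on $R$, $\delta$ and a degree bound, such that triples from a finite set $F$ have at most $c_R|F|$ $R$-medians in total.
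\end{lem}

\begin{proof}
Fix $o\in F$ and a geodesic $\gamma_y$ from $o$ to each $y\in F$. Let $F_n$ be the set of points $\gamma_y(n)$ such that $\lfloor(y|y')_o\rfloor=n$ for some $y'\in F\setminus\{y\}$. By (G1), every $R$-median is an $(R+\delta)$-median of a triple $o,y,y'$ in $F$. By (G1) and (G2), it is then within $O(R+\delta)$ of $F\cup\bigcup_nF_n$. So it suffices to bound $\sum_n|F_n|$.

Let $s(n)$ be the largest size of a subset of $F$ in which distinct points have Gromov product less than $n$ at $o$. The function $s$ is nondecreasing and bounded by $|F|$. We claim that
\[
s(n+1)\ge s(n-2\delta)+|F_n|/\beta_{8\delta}.
\]
Summing over $n$ then gives $\sum_n|F_n|\le(2\delta+1)\beta_{8\delta}|F|$.

Choose $J\subseteq F_n$ with points more than $8\delta$ apart and $|J|\ge|F_n|/\beta_{8\delta}$. For $q\in J$ let $y_q,y_q'$ be a pair defining $q$. Points from the pairs of distinct $q,q'$ have product less than $n$. Otherwise \eqref{four} gives $(q|q')_o\ge n-4\delta$, so that $d(q,q')\le8\delta$.

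Take a set realising $s(n-2\delta)$. Delete every $z$ with $(z|y_q)_o\ge n-\delta$ for some $q\in J$. By \eqref{four}, at most one point is deleted for each $q$, and the remaining points have product less than $n$ with every $y_q$ and $y'_q$. Now add all the $y_q$ and $y'_q$. Each added point has product at least $n$ with itself, so these are $2|J|$ new points. All products of distinct points in the resulting set are less than $n+1$, which proves the claim.
\end{proof}

\begin{defn}
A set is \emph{cohesive} if, whenever it is split into two nonempty parts, the hulls of the parts are at distance at most $L$.
\end{defn}

\begin{lem}\label{cohesive}
\begin{enumerate}
\item Suppose a collection of cohesive sets is connected under the relation of having hulls at distance at most $L$. Then its union is cohesive. In particular, increasing unions of cohesive sets are cohesive.
\item If $A$ is cohesive, every $p\in\hull(A)$ is an $(L+\delta)$-median of three points of $A$.
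\end{enumerate}
\end{lem}

\begin{proof}
(1) A splitting of the union either splits one of the sets or separates two related sets.

(2) Let $p\in[x,y]$ with $x,y\in A$, and consider the $1$-Lipschitz function $t(z)=(y|z)_x$. If $|t(z)-t(p)|\le L$ for some $z\in A$, we are done by (G2). Otherwise $A$ splits into the parts $\{t<t(p)-L\}$ and $\{t>t(p)+L\}$, which contain $x$ and $y$ respectively. For $q\in[z,z']$ we have $(z|q)_x\ge(z|z')_x$, so $t(q)\ge\min\{t(z),t(z')\}-2\delta$ by \eqref{four}. Exchanging $x$ and $y$ gives $t(q)\le\max\{t(z),t(z')\}+2\delta$. The hulls of the two parts are therefore at distance at least $2L-4\delta>L$, a contradiction.
\end{proof}

\section{Bernoulli graphs are hyperfinite on small sets}\label{smallsets}

\subsection{Groups with a compact open subgroup}

Let $H$ be a noncompact compactly generated lcscu group with a compact open subgroup $U$. Equip $\Omega=H/U$ with a Cayley--Abels graph, that is, a connected locally finite $H$-invariant graph structure. It is quasi-isometric to $H$.

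Let $x$ consist of an independent Haar random point $x_\omega$ in each coset $\omega\in\Omega$, with IID uniform labels $t_\omega\in[0,1]$. Translation gives a pmp action $H\acts X$ on such configurations. It is essentially free because the labels are distinct. The set $Y=\{x\mid x_U=1\}$ is a cross-section. Joining $x\in Y$ to $x_\omega^{-1}x$ for the neighbours $\omega$ of $U$ makes it a pmp graph whose components are copies of $\Omega$. We call it the \emph{Bernoulli graph} of $H$. When $H$ is discrete and $U$ is trivial, it is the Schreier graph of $H\acts[0,1]^H$.

\begin{prop}\label{bernoulli}
Bernoulli graphs are hyperfinite on small sets.
\end{prop}

The idea is that a rare event reveals a lot of information, while conditioning on a second, overlapping event adds only a bounded amount. Neighbours in a sparse set therefore nearly agree on where their information is located. The vector $u_\omega$ below is a discrete analogue of F\"ollmer's drift.

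\begin{proof}
A function $M$ on $Y$ is the same as an equivariant collection $(M_\omega)_{\omega\in\Omega}$ of random variables on $X$. Suppose their common mean is $m/2$, where $0<m<1$.

Choose further Haar random points $z_\omega\in\omega$, independently of each other and of $x$. The pairs $(z_\omega^{-1}x_\omega,t_\omega)$ are IID, independent of $z$, and permuted by $H$. Encode each as a sequence of fair signs. Then $x$ is determined by $z$ and IID signs $(\sigma_i)_{i\in I}$, where $I=\Omega\times\NN$. Also $\EE[M_\omega\mid z]=m/2$.

Put $I_\omega=B(\omega,n)\times\{1,\dots,n\}$. Replace $M_\omega$ by the integer nearest to $\EE[M_\omega\mid z,\sigma|_{I_\omega}]$, and then by $0$ on the event that the conditional mean of this integer given $z$ exceeds $m$. The change is equivariant and tends to zero in $L^1$ as $n\to\infty$. So we may assume that $M_\omega$ depends only on $z$ and the signs in $I_\omega$, and that $m_\omega:=\EE[M_\omega\mid z]\le m$. It suffices to find a partition such that, for adjacent $\omega,\omega'$ and $N=\min\{M_\omega,M_{\omega'}\}$,
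\begin{equation}\label{goal}
\EE\big[N\,;\ \omega,\omega'\text{ lie in different cells}\big]\le m\Big(\sqrt m+\frac{10}{\sqrt{\log(1/m)}}\Big).
\end{equation}

Order $I$ using IID uniform labels, and condition on this order and on $z$. If $m_\omega>0$, let $\nu_\omega$ be the law on signs with density $M_\omega/m_\omega$, and define
\[
u_\omega(i)=\EE_{\nu_\omega}[\sigma_i\mid\sigma_j,\ j<i].
\]
The random vector $u_\omega\in\ell^2(I)$ is defined wherever $M_\omega>0$. It is supported in $I_\omega$, and
\[
\prod_i(1+u_\omega(i)\sigma_i)=M_\omega/m_\omega\ge1/m .
\]
In particular $u_\omega\neq0$. Under $\nu_\omega$, the $i$th factor has conditional mean $1+u_\omega(i)^2\le e^{u_\omega(i)^2}$. Dividing each factor by its conditional mean gives a product of expectation one. Hence $\EE_{\nu_\omega}e^{-\|u_\omega\|^2}\le m$, and
\begin{equation}\label{large}
\nu_\omega\big[\|u_\omega\|^2\le\tfrac12\log(1/m)\big]\le\sqrt m .
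\end{equation}

Let $\alpha\le m$ be the conditional mean of $N$, which we may assume is positive. Let $\nu$ have density $N/\alpha$, and define $u$ from $\nu$ in the same way. We have $d\nu/d\nu_\omega\le m/\alpha$. The chain rule for relative entropy and Pinsker's inequality give
\[
\tfrac12\EE_\nu\|u-u_\omega\|^2\le D(\nu\,\|\,\nu_\omega)\le\log(m/\alpha).
\]
The same holds for $\omega'$. Thus $\EE[N\|u_\omega-u_{\omega'}\|^2]\le8\alpha\log(m/\alpha)\le3m$, and by Cauchy--Schwarz
\begin{equation}\label{close}
\EE\big[N\|u_\omega-u_{\omega'}\|\big]\le\sqrt3\,m .
\end{equation}

The probability vectors $p_\omega(i)=u_\omega(i)^2/\|u_\omega\|^2$ satisfy
\[
\|p_\omega-p_{\omega'}\|_1\le4\|u_\omega-u_{\omega'}\|/\|u_\omega\|.
\]
We sample from them using the usual exponential clock coupling. Take IID exponential variables $\xi_i$, and let $c(\omega)$ minimise $\xi_i/p_\omega(i)$. For two vectors $p,p'$, the probability that both select $i$ is
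\[
\Big(\sum_j\max\Big\{\frac{p(j)}{p(i)},\frac{p'(j)}{p'(i)}\Big\}\Big)^{-1}\ge\frac{\min\{p(i),p'(i)\}}{\sum_j\max\{p(j),p'(j)\}} .
\]
Summing over $i$, they disagree with probability at most $\|p-p'\|_1$.

Group the $\omega$ with $M_\omega>0$ according to $c(\omega)$, and make all other points singletons. The partition is invariant, and its cells are finite because $c(\omega)\in I_\omega$. Now \eqref{large} and \eqref{close} give \eqref{goal}, since $4\sqrt6<10$.
\end{proof}

\subsection{Nonuniform lattices}

\begin{prop}\label{cusps}
Let $\Gamma$ be a nonuniform lattice in a connected rank one simple Lie group with finite centre, and let $Z$ be the symmetric space. There is a pmp graph, hyperfinite on small sets, whose components are uniformly quasi-isometric to $Z$ and whose cost exceeds one if and only if that of $\Gamma\acts[0,1]^\Gamma$ does.
\end{prop}

\begin{proof}
Fix a dense sequence $(z_n)$ in $Z$, and place $(\gamma,n)\in\Gamma\times\NN$ at $\gamma z_n$. As a factor of the Bernoulli shift, choose a maximal $1$-separated subset of $\Gamma\times\NN$, treating $n=1,2,\dots$ in turn. Join points of this net at distance at most $5$. The resulting graph has degree at most a constant $\Delta$ and is uniformly quasi-isometric to $Z$.

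Let $Y$ be the set of $(x,n)\in[0,1]^\Gamma\times\NN$ such that $(1,n)$ lies in the net of $x$. It has finite measure, because the balls of radius $1/2$ about net points are disjoint and $\Gamma$ has finite covolume. After normalisation it is a pmp graph, and the statement about cost follows from (C1).

By \cite{GR}, $\Gamma$ acts cocompactly on the complement of an invariant union of disjoint horoballs. These fall into finitely many orbits and have virtually nilpotent stabilisers. Call the distance to the complement the \emph{depth}. Given $\eta$, fix an integer $D\ge3\Delta/\eta$, and let $M$ have integral $m$. Weight each edge by the smaller value of $M$ at its ends. For some $j\in\{10,20,\dots,10D\}$, the points with depth in $(j-5,j+5]$ carry mass at most $m/D$. So the edges crossing depth $j$ have weight at most $\eta m/3$. We cut them and partition the two sides separately.

Each component of the part deeper than $j$ lies in one horoball. Its connectedness relation is therefore hyperfinite, by the Ornstein--Weiss theorem for the stabilisers. Some finite subrelation cuts weight at most $\eta m/3$.

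To each remaining net point, assign equivariantly an element $\gamma$ such that $\gamma z_1$ is within a distance depending only on $D$. The fibres of this assignment are finite. Adjacent points receive elements which are equal or adjacent in a Cayley graph depending only on $D$. Let $M'(\gamma)$ be the sum of $M$ over the fibre of $\gamma$. The edges between the fibres of $\gamma$ and $\gamma'$ have weight at most $\Delta\min\{M'(\gamma),M'(\gamma')\}$. Apply Proposition \ref{bernoulli} to $M'$ and pull back the partition. This cuts weight at most $\eta m/3$, provided $m$ is small in terms of $\eta$.
\end{proof}

\section{Cost greater than one for hyperbolic graphs}\label{lower}

\begin{thm}\label{core}
Let $\Gr$ be a pmp graph which is hyperfinite on small sets. Suppose its components are uniformly hyperbolic and each has at least three boundary points. Then $\cost(\Rel)>1$.
\end{thm}

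\subsection{Proof outline}

We start from a very sparse graph that generates $\Rel$ and simplify it by folding. Its short edges form clusters, called sheets. The hulls of the sheets eventually come close to a definite proportion of all points. On the other hand, one round of folding multiplies their volume by at most a constant, and whenever the volume is small it is in fact much smaller. So it stays small forever, which is a contradiction.

Call $o\in Y$ \emph{central} if it is a $\delta$-median of triples of points arbitrarily far from $o$. Enlarging $\delta$, we may assume that the central points have measure $\rho>0$. Below, constants named $\theta$ or $C$ depend only on $\Gr$, and $C\geq1$.

Suppose $\cost(\Rel)=1$, and let $\e>0$. Take a generating graph of cost less than $1+\e/4$, and write it as a countable union of partial bijections of bounded displacement. Keep finitely many of them, and add those edges of $\Gr$ whose ends are no longer connected. If enough are kept, we get a generating graph $\Phi$ with bounded degree, bounded edge length, and cost less than $1+\e/2$.

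Let $V_0\subseteq Y$ be a maximal Borel set whose points are more than $2r$ apart in $\Phi$, with $r\ge2/\e$. Then $\mu(V_0)\le\e/2$. Let every other point choose an edge of $\Phi$ leading closer to $V_0$, and collapse the resulting finite trees. This gives a multigraph $(V_0,E_0)$ which generates $\Rel|_{V_0}$ and has edges of bounded length, with
\[
\intensity(V_0)\le\e,\qquad\intensity(E_0)\le\e .
\]
We call the elements of $V_0$ \emph{seeds}. Every point of $Y$ is within bounded distance of a seed.

\begin{defn}
A \emph{state} is a Borel multigraph $(V,E)$ of finite vertex and edge intensity, with $V\supseteq V_0$ positioned over $Y$, which has exactly one component over each component of $\Gr$. Each edge is designated \emph{inner} or \emph{outer}. The components of the graph of inner edges are the \emph{sheets}. Two sheets joined by an outer edge are \emph{neighbours}.

The distance between two sheets is the distance between their hulls. The \emph{length} of an outer edge is the distance between the sheets at its ends. A state is \emph{reduced} if all outer edges have length greater than $L$. Its \emph{size} $h$ is the volume of the family of hulls of sheets.
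\end{defn}

Several vertices may share a position. In metric statements we identify a vertex with its position.

\begin{defn}
A state is \emph{admissible} if:
\begin{itemize}
\item[(A1)] Every sheet is cohesive.
\item[(A2)] $\intensity(E)-\intensity(V)=\intensity(E_0)-\intensity(V_0)$.
\item[(A3)] Every vertex $v$ that is not a seed is a $2\delta$-median of three \emph{reference points}. For each reference point $t$ there is a \emph{witness} $w$, lying in the hull of the sheet of $v$ or of a neighbour of that sheet, with
\[
(w|t)_v\ge\max\{K/2,\ d(v,w)-2K\}.
\]
\end{itemize}
\end{defn}

Condition (A3) says that every added vertex is a genuine branch point. The reference points never change, which prevents errors from accumulating.

The \emph{initial state} is $(V_0,E_0)$ with all edges outer. It is admissible and has size at most $\e$. To \emph{contract} a state, declare all outer edges of length at most $L$ to be inner, repeat this countably many times, and take the union of the inner edges. The result is reduced. Contraction preserves (A1) by Lemma \ref{cohesive}, and it clearly preserves (A2) and (A3).

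\begin{prop}[Contraction]\label{contraction}
There are $\theta_1>0$ and $C_1$ such that a state with cohesive sheets and size $h\le\theta_1$ has a contraction of size at most $C_1h$.
\end{prop}

\begin{prop}[Self-improvement]\label{improvement}
In a reduced admissible state, the outer edges have intensity at most $3\e$. There are $\theta_2>0$ and $C_2$ such that if its size is at most $\theta_2$, then its size is at most $C_2\e$.
\end{prop}

\begin{prop}[Folding]\label{folding}
There are reduced admissible states $S_0,S_1,\dots$ with the following properties.
\begin{enumerate}
\item $S_0$ is the contraction of the initial state.
\item $S_{k+1}$ is the contraction of a state whose sheets are those of $S_k$ together with some singletons, at most one for every two outer edges of $S_k$.
\item Almost every central point is within distance $L$ of the hull of a sheet of $S_k$, for all large $k$.
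\end{enumerate}
\end{prop}

The theorem follows from these three propositions.

\begin{proof}[Proof of Theorem \ref{core}]
Choose $\e$ so small that
\[
(C_2+2)\e\le\theta_1,\qquad C_1(C_2+2)\e\le\theta_2,\qquad\beta_LC_2\e<\rho .
\]
Let $h_k$ be the size of $S_k$. Propositions \ref{contraction} and \ref{improvement} give $h_0\le C_2\e$. Suppose $h_k\le C_2\e$. The new singletons have intensity at most $2\e$, so $h_{k+1}\le C_1(C_2+2)\e\le\theta_2$. Hence $h_{k+1}\le C_2\e$. Thus this bound holds for all $k$. But (3) and Fatou's lemma give $\rho\le\beta_L\liminf_kh_k$, a contradiction.
\end{proof}

\subsection{Proof of the contraction estimate}

The next lemma is the only place where hyperfiniteness on small sets is used.

Given sets $W^*\subseteq W$, call $p$ an \emph{$R$-fork} of $(W,W^*)$ if for every $n$ it is an $R$-median of points $y_1,y_2,y_3$ such that, for each $i$,
\begin{itemize}
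\item some geodesic $[p,y_i]$ lies in $W^{+R}$, and
\item $y_i\in W^*$ or $d(p,y_i)\ge n$.
\end{itemize}

\begin{lem}\label{fork}
For each $R$ there are $\theta(R)>0$ and $C(R)$ with the following property. Let $W^*_A\subseteq W_A$ be families such that every point of every $W_A$ is an $R$-fork of $(W_A,W_A^*)$. If $\vol(W)\le\theta(R)$, then $\vol(W)\le C(R)\vol(W^*)$.
\end{lem}

\begin{proof}
Put $\eta=1/(2c_R\beta_R)$. The multiplicity $M$ of the family $W^{+R}$ has integral at most $\beta_R\vol(W)$. For $\theta(R)$ small, Definition \ref{smalldef} provides a partition for $M$ and $\eta$.

Fix a cell $P$ and an index $A$. Let $F$ consist of $P\cap W_A^*$ together with the points of $P\cap W_A^{+R}$ that are adjacent to a point of $W_A^{+R}\setminus P$. Given $p\in P\cap W_A$, take $n$ larger than the diameter of $P$. Follow each geodesic $[p,y_i]$ until it ends or is about to leave $P$. We stop at a point of $F$. By \eqref{metric}, moving $y_i$ towards $p$ along a geodesic does not increase Gromov products at $p$. So $p$ is an $R$-median of three points of $F$, and Lemma \ref{count} gives $|P\cap W_A|\le c_R|F|$.

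An edge $\{y,y'\}$ lies in $W_A^{+R}$ for at most $\min\{M(y),M(y')\}$ indices $A$. Summing over $A$ and averaging over cells by mass transport gives
\[
\vol(W)\le c_R\big(\vol(W^*)+\eta\beta_R\vol(W)\big).
\]
Hence $\vol(W)\le2c_R\vol(W^*)$.
\end{proof}

\begin{lem}\label{connected}
There are $\theta_0>0$ and $C_0$ such that every family $W$ of connected sets with $\vol(W)\le\theta_0$ satisfies $\vol(\hull W)\le C_0\vol(W)$.
\end{lem}

\begin{proof}
For a set $W_A$, let $Q_k$ be the union of all geodesics between points that are joined in $W_A$ by a path of length at most $2^k$. Then $Q_0=W_A$, and the $Q_k$ increase to $\hull(W_A)$. Cutting paths in half and using slimness gives $Q_{k+1}\subseteq Q_k^{+\delta}$.

Let $p\in[x,y]\subseteq Q_k$, with $x,y$ joined by such a path. Some $z$ on the path has $|(y|z)_x-d(x,p)|\le1$, so $p$ is a $2\delta$-median of $x,y,z$ by (G2). The geodesics $[p,x]$, $[p,y]$ and $[x,z]$ lie in $Q_k$, so $[p,z]\subseteq Q_k^{+\delta}$. Thus $p$ is a $2\delta$-fork of $(Q_k,W_A)$.

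Put $C_0=C(2\delta)$ and $\theta_0=\theta(2\delta)/(\beta_\delta C_0)$. If $\vol(Q_k)\le C_0\vol(W)$, then $\vol(Q_{k+1})\le\theta(2\delta)$, and Lemma \ref{fork} gives $\vol(Q_{k+1})\le C_0\vol(W)$. Conclude by induction and monotone convergence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{contraction}]
Let $h_j$ be the size after $j$ steps of the contraction, and put $C_1=C(L+\delta)$. Suppose $h_j\le C_1h$.

For a sheet $A'$ at step $j+1$, take the union of the sets $\hull(A)^{+L}$ over the sheets $A\subseteq A'$ at step $j$. This union is connected and contains $A'$. These unions form a family of volume at most $\beta_Lh_j$. If $\theta_1$ is small, Lemma \ref{connected} gives
\[
h_{j+1}\le C_0\beta_LC_1h\le\theta(L+\delta).
\]
Each $A'$ is cohesive, so by Lemma \ref{cohesive} and (G4) every point of $\hull(A')$ is an $(L+\delta)$-fork of $(\hull(A'),A')$. The position sets of the sheets $A'$ have volume at most $h$. Lemma \ref{fork} now gives $h_{j+1}\le C_1h$.

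If a point lies in the hulls of $n$ sheets of the contraction, then it lies in the hulls of $n$ distinct sheets at all late steps. So the bound passes to the limit by Fatou's lemma.
\end{proof}

\subsection{Proof of self-improvement}

\begin{proof}[Proof of Proposition \ref{improvement}]
Fix a sheet $A$. Call a point \emph{terminal} if it is a seed of $A$ or lies in the hull of a neighbour of $A$.

Let $v\in A$ be a vertex that is not a seed. If one of its witnesses $w$ lies in $\hull(A)$, then $w$ is on a geodesic between two vertices of $A$. One of these, say $w'$, satisfies $(v|w')_w\le\delta$, and we replace $w$ by $w'$. In this way $v$ acquires three \emph{successors}, each terminal or a vertex of $A$. By (A3), \eqref{four} and (G1), they are at distance at least $K/3$ from $v$, and $v$ is a $4\delta$-median of them.

\emph{Claim.} Let $p$ be any point, let $x$ be terminal or a vertex of $A$, and let $n\in\NN$. Then there is $y$ with $(p|y)_x\le7\delta$ which is either terminal or a vertex of $A$ with $d(p,y)\ge n$.

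Put $x_0=p$ and $x_1=x$. While $x_j$ is not terminal, use (G1) to choose a successor $x_{j+1}$ of $x_j$ with $(x_{j-1}|x_{j+1})_{x_j}\le5\delta$. By (G3), $(p|x_r)_{x_j}\le7\delta$ whenever $j\le r$. In particular $d(p,x_{j+1})\ge d(p,x_j)+K/3-14\delta$. So the sequence reaches a terminal point or goes to infinity, which proves the claim.

Apply the claim with $p=v$ to the three successors of $v$. By (G1) we obtain:
\begin{itemize}
\item[($*$)] For every $n$, the vertex $v$ is a $6\delta$-median of three points, each terminal or a vertex of $A$ at distance at least $n$ from $v$.
\end{itemize}

Suppose $A$ is finite and has no seed. Then ($*$) gives three points in hulls of neighbours. No two lie in the same hull, since otherwise $v$ would be within $O(\delta)$ of that hull by (G2) and (G4). So at least three outer edges meet $A$. Let $e$ be the intensity of outer edges and $f$ that of finite sheets. We have shown that $f\le\intensity(V_0)+\frac23e$. By (C2) for the inner edges, and by (A2),
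\[
e\le\intensity(E)-\intensity(V)+f\le\intensity(E_0)+\tfrac23e .
\]
Hence $e\le3\e$.

Choose a bridge for each outer edge. Let $A^*\subseteq\hull(A)$ consist of the seeds of $A$ and the endpoints in $\hull(A)$ of the bridges of the outer edges at $A$. The family $A^*$ has volume at most $\e+2e\le7\e$. By Lemma \ref{fork}, it remains to show that every $p\in\hull(A)$ is a $3L$-fork of $(\hull(A),A^*)$.

By Lemma \ref{cohesive}, $p$ is an $(L+\delta)$-median of three vertices of $A$. If all three are farther than $L+10\delta$ from $p$, apply the claim to each of them and use (G1). Otherwise $p$ is within $L+10\delta$ of a vertex $v\in A$. If $v$ is a seed we take the triple $v,v,v$, and if not we use ($*$). In all cases, $p$ is a $2L$-median of three points, each terminal or a vertex of $A$ as far from $p$ as we wish.

If one of these points $y$ lies in the hull of a neighbour, replace it by the corresponding bridge endpoint $a\in A^*$. We have $(p|y)_a=O(\delta)$ by (G5), so by \eqref{metric} the Gromov products at $p$ grow by at most $O(\delta)$. All three points now lie in $\hull(A)$, and (G4) completes the proof.
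\end{proof}

\subsection{Proof of the folding proposition}

Consider a reduced admissible state. Let $e,e'$ be distinct outer edges joining a sheet $A$ to sheets $B,B'$, possibly equal, with lengths $\ell,\ell'$. We call the pair \emph{foldable} if, in some order, they have bridges $[a,b]$ and $[a',b']$ starting in $\hull(A)$ with
\[
(b|b')_a\ge K .
\]
By (G4), both $(b|a')_a$ and $(a|b')_{a'}$ are $O(\delta)$. The first bound and \eqref{four} give $(a'|b')_a=O(\delta)$, and then \eqref{metric} gives $d(a,a')=O(\delta)$.

Let $m\in[a,b]$ be at distance $\lfloor(b|b')_a\rfloor$ from $a$. By (G2), it is a $2\delta$-median of $a,b,b'$ and lies within $O(\delta)$ of both bridges. Its distances $r_A,r_B,r_{B'}$ to the three hulls satisfy
\begin{equation}\label{lengths}
r_A\ge K,\qquad r_A+r_B=\ell+O(\delta),\qquad r_A+r_{B'}=\ell'+O(\delta).
\end{equation}
We \emph{fold} the pair in one of two ways.
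\begin{itemize}
\item \emph{Branch.} If $r_B,r_{B'}\ge K$, create a new vertex at $m$, forming a singleton sheet. Replace $e$ and $e'$ by three outer edges, from the new vertex to the two ends of $e$ and to the end of $e'$ in $B'$.
\item \emph{Slide.} Otherwise, say $r_B<K$, the other case being symmetric. Keep $e$, and replace $e'$ by an outer edge joining the end of $e$ in $B$ to the end of $e'$ in $B'$.
\end{itemize}
We say that the fold is \emph{located} at $a$.

A locally countable Borel graph has a Borel maximal matching. So we can choose a Borel maximal collection of disjoint foldable pairs, together with their bridges. A \emph{round} consists of folding all of these pairs and then contracting. Let $S_k$ be the result of applying $k$ rounds to $S_0$. The \emph{total length} of a state is the intensity of its outer edges, weighted by length.

\begin{lem}\label{round}
A round produces a reduced admissible state, and it lowers the total length by at least the intensity of the folds performed. Suppose two sheets are neighbours at distance $\ell$ before the round. Then afterwards the sheets containing them are equal or neighbours, or else some sheet is, for each of them, equal to it or a neighbour of it at distance less than $\ell$.
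\end{lem}

\begin{proof}
Both folds preserve connectedness, (A1) and (A2). Contraction does not increase any length.

In a branch, \eqref{lengths} shows that $r_A+r_B+r_{B'}\le\ell+\ell'-K+O(\delta)$. It also shows that $r_A,r_B<\ell$ and $r_A,r_{B'}<\ell'$. In a slide, the new edge has length
\[
\ell''\le r_B+r_{B'}\le\ell'-\ell+3K<\ell' .
\]
If $\ell''\le L$, then $B$ and $B'$ are merged by the contraction. If $\ell''>L$, the same inequality shows that $\ell<\ell'$. This proves the statements about lengths and neighbours.

It remains to check (A3). For a new vertex at $m$, the points $a,b,b'$ serve as both reference points and witnesses.

Let $v$ be an old vertex, with reference point $t$ and witness $w$. The witness remains valid unless it lies in the hull of a neighbour and the edge to that neighbour is removed. It also remains valid after a slide with $\ell''\le L$. In the other cases $d(v,w)>L$, and we choose a new witness $w'$, using (G5) to bound $\sigma=(v|w)_{w'}$.
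\begin{itemize}
\item After a branch, take $w'=m$. Then $\sigma=O(\delta)$ and $d(v,w'),d(w',w)\ge K$.
\item After a slide with $\ell''>L$, take $w'\in\hull(B)$ within distance $K$ of $m$. Then $\sigma\le K+O(\delta)$. One of $v,w$ lies in $\hull(A)$ and the other in $\hull(B')$, so $d(v,w'),d(w',w)>L$.
\end{itemize}
In both cases $w'$ lies in the hull of a neighbour of the sheet of $v$, and
\[
\sigma\le2K-\delta,\qquad d(v,w'),\ d(w',w)\ge2\sigma+K/2+\delta .
\]
Put $T=\max\{K/2,\ d(v,w')-2K\}$. Then $(w'|w)_v=d(v,w')-\sigma\ge T+\delta$. We also have
\[
d(v,w)=d(v,w')+d(w',w)-2\sigma\ge d(v,w')+\delta .
\]
Together with $d(v,w)>L$, this gives $(w|t)_v\ge d(v,w)-2K\ge T+\delta$. By \eqref{four}, $(w'|t)_v\ge T$, as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{folding}]
Only (3) remains. The initial total length is finite. By Lemma \ref{round}, the folds from all rounds together have finite intensity. So almost surely only finitely many folds are located in any bounded set.

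Sheets only grow. Call their increasing unions \emph{limit sheets}. Two distinct limit sheets are \emph{linked} if they contain vertices whose sheets in $S_k$ are neighbours for all large $k$. Distances are integers and do not increase, so they stabilise. Hence linked sheets are at distance greater than $L$, and a bridge between them is a bridge between the corresponding sheets of $S_k$ for all large $k$.

\emph{The graph of links is connected over each component of $\Gr$.} It suffices to show that two vertices whose sheets at some stage are equal, or are neighbours at distance $\ell$, have limit sheets connected by links. We use induction on $\ell$. If the sheets stay equal or neighbours forever, the limit sheets are equal or linked. Otherwise, at the first failure, Lemma \ref{round} reduces the assertion to two instances with smaller $\ell$.

\emph{No two links are foldable.} Suppose $A$ is linked to distinct $B,B'$, with bridges $[a,b]$ and $[a',b']$ such that $(b|b')_a\ge K$. Then $S_k$ has a foldable pair with these bridges for all large $k$. By maximality, one of its two edges takes part in a fold in that round. By (G5), that fold is located within $O(\delta)$ of $a$, $b$, $a'$ or $b'$. This puts infinitely many folds in a bounded set, which is impossible.

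Now let $A_0,\dots,A_r$ be a simple path of links, with $x\in A_0$ and $y\in A_r$. We claim that
\begin{equation}\label{passes}
\text{each }\hull(A_i)\text{ contains a point }q\text{ with }(x|y)_q\le K+3\delta .
\end{equation}
Let $[a_i,b_i]$ be a bridge from $\hull(A_{i-1})$ to $\hull(A_i)$, and put $b_0=x$ and $b_{r+1}=y$. For $1\le i\le r$, (G4) gives $(b_{i-1}|a_i)_{b_i}\ge L-O(\delta)$. Also $(a_i|b_{i+1})_{b_i}<K$. For $i<r$ this holds because links are not foldable, and for $i=r$ it holds by (G4). So $(b_{i-1}|b_{i+1})_{b_i}\le K+\delta$ by \eqref{four}. Since $d(b_i,b_{i+1})>L$ for $i<r$, (G3) proves \eqref{passes} with $q=b_i$.

Finally, let $o$ be central. Seeds are coarsely dense, so by (G1) $o$ is a $3\delta$-median of three seeds. Take a minimal tree of links connecting their limit sheets. Some limit sheet $A$ lies on all three paths between them in this tree.

Suppose $d(o,\hull(A))>L$, and let $a\in\hull(A)$ be nearest to $o$. By (G1), two of the seeds, say $x$ and $y$, satisfy $(a|x)_o,(a|y)_o\le4\delta$. For every $q\in\hull(A)$, (G4) gives $(a|q)_o\ge L-O(\delta)$, so $(q|x)_o,(q|y)_o\le5\delta$. Then $(x|o)_q,(y|o)_q\ge L-5\delta$, and so $(x|y)_q\ge L-6\delta$. This contradicts \eqref{passes}.

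Thus $o$ is within distance $L$ of $\hull(A)$, and hence of the hull of a sheet of $S_k$ for all large $k$.
\end{proof}

\section{Applications}\label{applications}

\subsection{Hyperbolic groups, connected groups and products}

\begin{proof}[Proof of Theorem \ref{hyp}]
Suppose first that $G$ has a compact open subgroup. Its Bernoulli graph has cost greater than one by Proposition \ref{bernoulli} and Theorem \ref{core}. This includes the statement for discrete groups.

In general we use the structure theory of \cite{CCMT}. An amenable non-elementary hyperbolic group is never unimodular. A nonamenable one is, modulo a compact normal subgroup $N$, either totally disconnected or a virtually connected rank one simple Lie group. In the first case $G$ has a compact open subgroup. In the second, let $H$ be the preimage of a cocompact lattice of $G/N$. It is closed, cocompact, unimodular and non-elementary hyperbolic, and $N$ is a compact open subgroup of it. So $H$ has a free action of cost greater than one, which we induce to $G$.
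\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
That (2) implies (1) is Theorem 1.1 of \cite{Mel}. That (1) implies (3) follows from Theorem \ref{hyp}. Here we may assume the simple quotient has finite centre, since otherwise we must argue separately, as explained in the next sentence. Throughout, and in particular in (3), a simple Lie group of real rank one is understood to have finite centre, so that a compact extension of it is non-elementary hyperbolic.

Assume (3), and let $N$ be the amenable radical of $G$. It is unimodular, being closed and normal. If it is noncompact, it is doubly recurrent, because it acts trivially on $(G/N)^2$. If it is compact, then $G/N$ is a nontrivial centre-free semisimple Lie group without compact factors, of real rank at least two by (3). Such a group has an amenable doubly recurrent subgroup, by Lemma 4.1 of \cite{FMW} as applied in Section 5 of \cite{Mel}. Its preimage in $G$ is as required.
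\end{proof}

\begin{proof}[Proof of Theorem \ref{products}]
If $G_1$ has rank one and $G_2$ is compact, the product is non-elementary hyperbolic, and Theorem \ref{hyp} applies. If $G_1$ has higher rank, the product has an amenable doubly recurrent subgroup contained in $G_1$, see Section 5.1 of \cite{Mel}.

Suppose $G_2$ is noncompact, and write it as an increasing union of compactly generated open subgroups $H_n$. If these are all compact, then $G_2$ is an amenable noncompact normal subgroup, and Mellick's criterion applies. Otherwise we may assume that $H_1$ is noncompact. Each $G_1\times H_n$ then has fixed price one by Slutsky's theorem on products \cite{Slu}. Given a free action of $G_1\times G_2$, a cross-section for $G_1\times H_1$ is a cross-section for all of these groups. Its orbit relation is an increasing union of aperiodic relations of cost one, so it has cost one by (C3).
\end{proof}

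\subsection{Groups without fixed price}

\begin{proof}[Proof of Theorem \ref{rankone}]
The group $G$, its cocompact lattices, and infinite hyperbolic Kazhdan groups all have free actions of cost greater than one, by Theorem \ref{hyp}. Nonuniform lattices do too, by Proposition \ref{cusps} and Theorem \ref{core}. It remains to find free actions of cost arbitrarily close to one. For infinite countable Kazhdan groups this is the theorem of \cite{HP}.

We claim that some lattice $\Lambda<G$ has such actions. If $G$ is locally isomorphic to $\mathrm{Sp}(n,1)$ with $n\ge2$, or to $F_4^{-20}$, its lattices are Kazhdan. In the remaining cases some cocompact lattice surjects onto $\ZZ$ with finitely generated kernel.
\begin{itemize}
\item For $\mathrm{SU}(n,1)$ with $n\ge2$, this is proved in \cite{LP}.
\item For $\mathrm{SO}(n,1)$ with $n\ge3$, cocompact arithmetic lattices of simplest type virtually embed in right-angled Coxeter groups \cite{BHW}, so they are virtually RFRS \cite{Ago}. Their first $\ell^2$-Betti number vanishes, so a finite index subgroup has such a surjection by \cite{Kie}.
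\end{itemize}
If the kernel has $s$ generators, the preimage of $k\ZZ$ has index $k$ and $s+1$ generators. Inducing a free action from it gives an action of $\Lambda$ of cost at most $1+s/k$. This proves the claim.

Inducing from $\Lambda$ gives free actions $G\acts X$ of cost arbitrarily close to one. For any lattice $\Gamma$, the action induced from $\Gamma\acts X$ is $X\times G/\Gamma$, an extension of $X$. By (C3),
\[
\cost(\Gamma\acts X)-1\le\vol(G/\Gamma)\,\big(\cost(G\acts X)-1\big).
\]
So $\Gamma$ also has free actions of cost arbitrarily close to one.
\end{proof}

\subsection{Amenability cannot be weakened to fixed price one}

\begin{proof}[Proof of Theorem \ref{sharp}]
Index a generalised Cartan matrix by the vertices of a pentagon, with off-diagonal entries $0$ for adjacent vertices and $-2$ otherwise. Its Weyl group $W$ is the right-angled pentagon group. Let $\Delta$ be the positive building of the associated split Kac--Moody group over $\mathbb F_5$, and let $G$ be the group of type-preserving automorphisms of $\Delta$.

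This is Bourdon's building \cite{Bou}. The graph product $\Gamma$ of five copies of $\ZZ/6\ZZ$ over the pentagon is a non-elementary hyperbolic group acting simply transitively on its chambers. So $\Gamma$ is a cocompact lattice in $G$, and $G$ is unimodular and non-elementary hyperbolic. By Theorem \ref{hyp}, neither $G$ nor $\Gamma$ has fixed price one.

Let $H<G$ be the image of the negative Borel subgroup. We use the following facts about twin buildings, see \cite{AB}.
\begin{itemize}
\item The $H$-orbits of chambers are the fibres of the codistance $\Delta\to W$ from the standard negative chamber.
\item A chamber of codistance $w$ has a finite stabiliser $H_w$, of order a constant times $5^{|w|}$.
\item In a spherical residue the codistances fill a coset of the corresponding finite subgroup of $W$, and exactly one chamber has the longest of them.
\end{itemize}
There are at most $5\cdot4^{n-1}$ elements of length $n$ in $W$, so $\sum_w|H_w|^{-1}<\infty$. Thus $H$ is a lattice in $G$, as observed in \cite{Rem}. It is doubly recurrent, since $(G/H)^2$ has finite measure, and it is measure equivalent to $\Gamma$. It remains to show that $H$ has fixed price one.

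Say that a chamber $c$ of codistance $w$ has \emph{level} $|w|$. For each generator $s$ with $|ws|>|w|$, join $c$ to the unique chamber $c^s$ of codistance $ws$ in its $s$-panel. This defines a connected $H$-invariant graph in which every edge changes the level by one. We claim that the subgraph $\Delta_n$ on the chambers of level at least $n$ is connected for every $n$.

Assume this for $n$, and take a path in $\Delta_n$ with ends in $\Delta_{n+1}$. Each visit to level $n$ has the form $c^s,c,c^t$. The generators that shorten the codistance of $c$ commute pairwise, so they form at most an edge of the pentagon. The other generators therefore span a connected subgraph of the pentagon. So it suffices to join $c^s$ to $c^t$ in $\Delta_{n+1}$ when $s$ and $t$ commute. In that case $(c^s)^t=(c^t)^s$, since both are the chamber of longest codistance in the $\{s,t\}$-residue of $c$. This proves the claim.

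Let $H\acts X$ be any free pmp action. The quotient $(X\times\Delta_n)/H$ has measure $\sum_{|w|\ge n}|H_w|^{-1}$. It carries a relation stably orbit equivalent to that of $X$, which is generated by the edges of $\Delta_n$. Each chamber has at most five upward edges, so (C1) gives
\[
\cost(H\acts X)-1\le5\sum_{|w|\ge n}|H_w|^{-1}.
\]
The right side tends to zero as $n\to\infty$.
\end{proof}

\end{document}
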